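\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S^1}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Measurable rigidity on the circle]{Measurable rigidity for finitely generated groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finitely generated group act on the circle by $C^r$ diffeomorphisms, $r>2$, minimally and without an invariant probability measure. We prove that a finite-to-one equivariant Borel map to any other $C^r$ action on the circle is either singular with respect to Lebesgue measure, or agrees almost everywhere with a $C^r$ covering map. In particular, two such actions are measurably isomorphic only if they are $C^r$ conjugate, and a topological conjugacy is either smooth or singular.

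This extends the measurable rigidity of Fuchsian lattices to nonlinear actions, with no assumption of expansion, discreteness or closeness to rotations. The main step is a weak type inequality which transfers distortion estimates from one action to the other along the graph of a map that is only measurable.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Ga$ be a finitely generated group, and let
$$\rho_1,\rho_2:\Ga\to \Diff^r_+(\S)$$
be two actions on the circle $\S=\R/\Z$. Throughout, $2<r\le\infty$ or $r=\omega$, and a non-integer $r$ refers to the usual H\"older class. Both actions preserve the class of the Lebesgue measure $\Leb$. This paper concerns the following rigidity problem: if the two actions are isomorphic as actions on a measure space, must they be smoothly conjugate?

For lattices in $\operatorname{PSL}_2(\R)$ the answer is classical, and it is the form that Mostow rigidity takes in dimension two. By Sullivan \cite[Theorem 5]{Su} (see also Tukia \cite{Tu}), an equivariant Borel bijection is either singular or M\"obius. The proofs use hyperbolic geometry and the invariance of the cross ratio, and neither is available for a group of diffeomorphisms. The nonlinear problem is discussed in \cite[Section 3.6]{NaB}. It has been solved only under additional assumptions on the group or on the map, which we recall below. We solve it for all $r>2$.

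\subsection*{Measurable rigidity}
A Borel map $f:\S\to\S$ is \emph{equivariant} if $f\circ\rho_1(\ga)=\rho_2(\ga)\circ f$ almost everywhere, for each $\ga\in\Ga$. It is \emph{singular} if $f_*\Leb\perp\Leb$. We call $f$ \emph{essentially injective} (resp. \emph{essentially finite-to-one}) if its restriction to some conull Borel set is injective (resp. has finite fibers).

\begin{theorem}\label{main}
Suppose that $\rho_1$ is minimal and preserves no probability measure. Let $f:\S\to\S$ be an equivariant Borel map which is essentially finite-to-one. Then exactly one of the following holds:
\begin{enumerate}
\item $f$ is singular;
\item $f$ agrees almost everywhere with a $C^r$ covering map $\S\to\S$ with nowhere vanishing derivative.
\end{enumerate}
In the second case, if $f$ is essentially injective, then it agrees almost everywhere with a $C^r$ diffeomorphism conjugating $\rho_1$ to $\rho_2$.
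\end{theorem}

Nothing is assumed about the dynamics of $\rho_2$. The two actions are not assumed to be topologically conjugate, and $f$ is not assumed to be continuous or monotone. The following consequences also appear to be new.

\begin{cor}\label{top}
Let $\rho_1$ be as in Theorem \ref{main}. A homeomorphism conjugating $\rho_1$ to $\rho_2$ is either a $C^r$ diffeomorphism or has zero derivative almost everywhere. In particular, every absolutely continuous conjugacy is of class $C^r$.
\end{cor}

\begin{cor}\label{cent}
Let $\rho_1$ be as in Theorem \ref{main}. The centralizer of $\rho_1(\Ga)$ in the group of measure class preserving automorphisms of $(\S,\Leb)$ is a finite cyclic group of $C^r$ diffeomorphisms.
\end{cor}

\subsection*{On earlier rigidity results}
Shub and Sullivan \cite{SS} proved that an absolutely continuous conjugacy between $C^r$ expanding maps of the circle is $C^r$. For groups, Ghys and Tsuboi \cite{GT} showed that a $C^1$ conjugacy between non-free $C^r$ actions without finite orbits is $C^r$. Navas \cite{Na07} extended this to bi-Lipschitz conjugacies between minimal non-free actions which are assumed to be ergodic. He also treated absolutely continuous conjugacies for minimal groups generated by elements close to rotations \cite{Na04}. For real-analytic groups, Rebelo obtained topological and measurable rigidity theorems when the generators are close to the identity \cite{Re99, Re01}, and Eskif and Rebelo proved topological rigidity for locally non-discrete groups \cite{ER}.

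\begin{Rmk}
Even the ergodicity of $\rho_1$ is a nontrivial matter. It was conjectured by Ghys and Sullivan. It is known under property $(\star)$ of Deroin, Kleptsyn and Navas \cite{DKN09}, for large classes of real-analytic groups \cite{DKN18, A+}, and for Thompson's group $T$ \cite{Cz}. We need it in the generality of Theorem \ref{main}, so we include a proof (Corollary \ref{erg}). Ergodicity by itself does not give rigidity, as the first example below shows.
\end{Rmk}

\subsection*{On the hypotheses}
None of the assumptions on $\Ga$, $\rho_1$ and $f$ can be dropped.
\begin{enumerate}
\item \emph{Finite generation.} The Fuchsian group of a $\Z^3$-cover of a closed surface acts minimally and ergodically on $\S$ and is of convergence type \cite{LS}. By Astala and Zinsmeister \cite{AZ}, it has nontrivial deformations with absolutely continuous boundary maps.
\item \emph{Minimality.} Non-minimal actions can have bi-Lipschitz conjugacies which are not $C^1$ \cite[Theorems B and C]{Na07}.
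\item \emph{No invariant measure.} A $C^\infty$ diffeomorphism with Liouville rotation number can be conjugate to a rotation by an absolutely continuous map which is not $C^1$ \cite{Ma}.
\item \emph{Finite fibers.} A ramified holomorphic map between closed hyperbolic Riemann surfaces lifts to an inner function of infinite degree. Its boundary values form an equivariant map which is neither singular nor a covering.
\end{enumerate}
Our argument does not cover the case $r=2$.

\subsection*{Graph measures and the proof of the main theorem}
The graph of $f$ is invariant under the self-joining $(\rho_1\times\rho_2)(\Ga)$. It carries two measures, one lifted from each circle; this is the set-up used for linear groups by Kim and Oh \cite{KO}. If $f$ is not singular, the density of one measure with respect to the other is an integrable function $J>0$ such that
\begin{equation}\label{coh}
\rho_2(\ga)'(f(x))\,J(x)=J(\rho_1(\ga)x)\,\rho_1(\ga)'(x).
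\end{equation}
Following Shub and Sullivan, we would like to magnify this equation near a density point. There are two obstacles.

First, $\rho_1$ need not be expanding. We show that, given any two nearby points, some interval close to one of them can be magnified to a fixed interval $U$ with bounded distortion (Proposition \ref{expand}). The proof combines the shortest word arguments of Sacksteder \cite{Sa} with cross ratio estimates of the kind used in one-dimensional dynamics \cite{dMvS}.

Second, the same words must be controlled for $\rho_2$. Since $f$ is only measurable, the image $f(U)$ may be dense in the circle, and the combinatorics of intervals on the first circle says nothing about intervals on the second. We prove instead that the prefixes $g_k$ of our words satisfy
$$\Leb\Big\{y\in U:\ \sum_k \big(\rho_1(g_k)'(y)\,J(\rho_1(g_k)y)\big)^{1+\alpha}\ge t^{1+\alpha}\Big\}\le \frac{C\,\|J\|_{L^1}}{t}$$
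for a suitable $\alpha>0$ (Proposition \ref{weak}). By \eqref{coh}, this bounds the derivatives of $\rho_2$ at many individual points, and two such points suffice to control the interval between them.

In the limit, $J$ becomes, on a set of positive measure, the quotient of a $C^1$ function of $x$ by a $C^1$ function of $f(x)$. Since $\rho_1$ preserves no measurable affine structure, equation \eqref{coh} can then be solved for $f$.

\subsection*{Organization}
Section \ref{pre} contains distortion estimates. In section \ref{con}, we construct contractions with bounded distortion for $\rho_1$ and rule out invariant affine structures. In section \ref{gra}, we introduce the graph measures and transfer the distortion bounds to $\rho_2$. Theorem \ref{main} and its corollaries are proved in section \ref{pro}.

\section{Preliminaries}\label{pre}
From now on $\rho_1$ is minimal and preserves no probability measure. We write $\ga x$ and $\ga'(x)$ for $\rho_1(\ga)x$ and $\rho_1(\ga)'(x)$, and $|E|$ for $\Leb(E)$. When computing on an arc, we lift it and all maps to $\R$. Fix $0<\alpha<1$ such that $C^r\subset C^{2+\alpha}$.

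We use two classical facts.

\begin{theorem}[{Sacksteder \cite{Sa}; see \cite[Th\'eor\`eme F]{DKN07}}]
A subgroup of $\Diff^2_+(\S)$ which preserves no probability measure contains an element with a hyperbolic fixed point.
\end{theorem}

\begin{theorem}[{Sternberg \cite{St}; see \cite[Section 3.6]{NaB}}]\label{stern}
Near a hyperbolic fixed point, a $C^r$ diffeomorphism of an interval is $C^r$ conjugate to its linear part.
\end{theorem}

Fix $h\in\Ga$ and $p\in \S$ with $hp=p$ and $h'(p)<1$. Fix a compact arc $U$ centered at $p$ with $\max_U h'<1$, and a finite symmetric generating set $S$ of $\Ga$ containing $h$. Constants implied by $\lesssim$ and $\asymp$ depend only on these choices and on the two actions.

A \emph{word} is a finite sequence $(s_1,\dots,s_N)$ in $S$. Its \emph{prefixes} are $g_k=s_k\cdots s_1$ for $0\le k\le N$, with $g_0$ the identity, and its \emph{product} is $g_N$.

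\subsection*{Distortion of cross ratios}
For a diffeomorphism $g$, set
$$D_g(x,y)=\log\frac{g'(x)g'(y)(x-y)^2}{(gx-gy)^2},\qquad D_g(x,x)=0.$$
Then $D_{g_1g_2}(x,y)=D_{g_1}(g_2x,g_2y)+D_{g_2}(x,y)$. We use the cross ratio
$$\chi(a,q,y,b)=\frac{(y-q)(b-a)}{(y-a)(b-q)}.$$

\begin{lemma}\label{gen}
There is $C_0\ge1$ such that every $s\in\rho_1(S)\cup\rho_2(S)$ satisfies the following.
\begin{enumerate}
\item If $|x-y|\le1$, then $|D_s(x,y)|\le C_0|x-y|^{1+\alpha}$.
\item If $a<q<y<b$ or $a>q>y>b$, and $|b-a|\le 1$, then
$$\Big|\log\frac{\chi(sa,sq,sy,sb)}{\chi(a,q,y,b)}\Big|\le C_0\min(|q-a|,|b-q|)\,|b-a|^{\alpha}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z=(x+y)/2$. By Taylor's formula, both $s'(x)s'(y)$ and $\big(\frac{sx-sy}{x-y}\big)^2$ equal $s'(z)^2+O(|x-y|^{1+\alpha})$. This gives (1).

For (2) we may assume $a<b$. Let $\Phi(u,v)=\log\frac{su-sv}{u-v}$. By (1),
$$\partial_u\partial_v\Phi(u,v)=\frac{e^{D_s(u,v)}-1}{(u-v)^2}=O(|u-v|^{\alpha-1}).$$
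The logarithm in (2) equals
$$\Phi(q,y)+\Phi(a,b)-\Phi(a,y)-\Phi(q,b)=-\int_a^q\!\!\int_y^b\partial_u\partial_v\Phi\,dv\,du.$$
Finally, $\int_a^q\int_q^b|u-v|^{\alpha-1}dv\,du\le\alpha^{-1}\min(q-a,b-q)(b-a)^\alpha$.
\end{proof}

Hence, for either action, the prefixes of a word satisfy
\begin{equation}\label{Dsum}
|D_{g_k}(x,y)|\le C_0\sum_{j<k}|g_jx-g_jy|^{1+\alpha}\qquad\text{whenever } |x-y|\le 1.
\end{equation}

\subsection*{Koebe type estimates}
\begin{lemma}\label{koebe}
Let $I=[v,w]$ be a compact interval.
\begin{enumerate}
\item If $|D_g|\le1$ on $I\times I$, then on $I$ we have
$$e^{-2}\min(g'(v),g'(w))\le g'\le e^2\max(g'(v),g'(w)).$$
\item Let $g_n$ be $C^2$ diffeomorphisms, and let $\la_n>0$ and $A\ge 1$. Suppose that $A^{-1}\le g_n'/\la_n\le A$ on $I$ and $|D_{g_n}(x,y)|\le A|x-y|^{1+\alpha}$ on $I\times I$. Then a subsequence of $g_n'/\la_n$ converges in $C^1(I)$ to a positive function.
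\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi=(g')^{-1/2}$, so that $gy-gx=(y-x)e^{-D_g(x,y)/2}/\big(\varphi(x)\varphi(y)\big)$. For $x<y<z$, multiply the identity $gz-gx=(gz-gy)+(gy-gx)$ by $\varphi(x)\varphi(y)\varphi(z)$. This gives
\begin{multline}\label{three}
(z-x)e^{-D_g(x,z)/2}\varphi(y)\\=(z-y)e^{-D_g(y,z)/2}\varphi(x)+(y-x)e^{-D_g(x,y)/2}\varphi(z).
\end{multline}
Taking $x=v$ and $z=w$ proves (1).

For (2), note that \eqref{three} is homogeneous in $\varphi$, so it holds for $\varphi_n=(g_n'/\la_n)^{-1/2}$. Taking $y$ to be the midpoint of $[x,z]$, we get
$$\varphi_n(x)+\varphi_n(z)-2\varphi_n(y)=O(|z-x|^{1+\alpha})$$
uniformly in $n$. So the slope of $\varphi_n$ over $[x,z]$ differs by $O(|z-x|^\alpha)$ from its slope over either half. Summing over successive halves, this slope differs by $O(|z-x|^\alpha)$ from both $\varphi_n'(x)$ and $\varphi_n'(z)$. Thus the functions $\varphi_n'$ are uniformly bounded and uniformly $\alpha$-H\"older, and the Arzel\`a--Ascoli theorem applies.
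\end{proof}

The next lemma controls a word on an interval using only its derivatives at the two endpoints. We will apply it to $\rho_2$.

\begin{lemma}\label{two}
Let $g_0,\dots,g_N$ be the prefixes of a word, acting through $\rho_1$ or $\rho_2$. Let $I=[v,w]$, and suppose that
$$\sum_{k=0}^N\big(g_k'(v)^{1+\alpha}+g_k'(w)^{1+\alpha}\big)\le R\quad\text{and}\quad e^4C_0R\,|I|^{1+\alpha}\le1 .$$
Then $|D_{g_N}(x,y)|\le e^4C_0R\,|x-y|^{1+\alpha}$ on $I\times I$, and $g_N$ satisfies the conclusion of Lemma \ref{koebe}(1).
\end{lemma}
\begin{proof}
We prove both claims for each $g_k$ by induction. They are clear for $k=0$. If they hold for all $j<k$, then
$$|g_jx-g_jy|\le e^2\max(g_j'(v),g_j'(w))\,|x-y|\qquad\text{for $x,y\in I$ and $j<k$}.$$
By \eqref{Dsum}, $|D_{g_k}(x,y)|\le e^4C_0R|x-y|^{1+\alpha}\le 1$ on $I\times I$. So Lemma \ref{koebe}(1) applies to $g_k$.
\end{proof}

\section{Controlled contractions and affine structures}\label{con}
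This section concerns only the action $\rho_1$.

\begin{Def}\label{defc}
Let $C\ge1$. A word with prefixes $g_0,\dots,g_N$ is \emph{$C$-controlled} if the following two conditions hold.
\begin{enumerate}
\item $C^{-1}|g_kU|\le g_k'\le C|g_kU|$ on $U$, for all $k$.
\item For every $t>0$ and $z\in\S$, at most $C$ indices $k$ satisfy both $z\in g_kU$ and $t/2<|g_kU|\le t$.
\end{enumerate}
\end{Def}

\subsection*{Existence of controlled words}
\begin{prop}\label{expand}
There is $C\ge1$ with the following property. For every open arc $T$ with $0<|T|\le 1/2$, there is a $C$-controlled word whose product $g$ satisfies
$$gU\subset T\quad\text{and}\quad gU\subset[x-C|gU|,\,x+C|gU|]$$
for one of the two endpoints $x$ of $T$.
\end{prop}

\begin{proof}
By minimality, $T$ meets the orbit $\Ga p$. Among all words whose product sends some point of $T$ to $p$, choose a shortest one, say $(s_1,\dots,s_n)$. Let $w_k$ be its prefixes, let $w=w_n$, and let $q=w^{-1}p\in T$. Write
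$$T_k=w_kT=(a_k,b_k),\qquad q_k=w_kq,\qquad d_k=\min(q_k-a_k,\,b_k-q_k).$$
We have
\begin{equation}\label{sep}
q_k\notin T_j\qquad\text{for all } 0\le j<k\le n .
\end{equation}
Indeed, otherwise the shorter word $(s_1,\dots,s_j,s_{k+1},\dots,s_n)$ would send the point $w_j^{-1}q_k\in T$ to $p$.

\medskip
\noindent{\bf Claim (1): $\sum_k d_k|T_k|^\alpha\lesssim1$.}
Fix $t=2^{-i}$ with $i\ge0$. Consider the indices $k$ with $t/2<|T_k|\le t$ and $d_k=q_k-a_k$. Suppose that a point $z$ lies in $(a_j,q_j)\cap(a_k,q_k)$ for two such indices $j<k$. Then $q_j,q_k\in(z,z+t/2]$, and \eqref{sep} forces
$$q_k\ge b_j>q_j+t/4.$$
So $z$ cannot lie in three of the arcs $(a_k,q_k)$, and the sum of their lengths is at most $2$. The indices with $d_k=b_k-q_k$ are treated symmetrically. Therefore the sum in the claim is at most $4\sum_{i\ge0}2^{-i\alpha}$.

\medskip
\noindent{\bf Claim (2):} \emph{there is a constant $0<\sigma<1/2$, independent of $T$, such that}
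\begin{equation}\label{wk}
w_k'\asymp d_k/d_0\quad\text{on }M:=[q-\sigma d_0,\,q+\sigma d_0],\quad\text{for all }k.
\end{equation}
Let $y\in(q,b_0)$, and put $u_k=w_ky-q_k$ and $\chi_k=\chi(a_k,q_k,w_ky,b_k)$. By Lemma \ref{gen}(2) and Claim (1), we have $\chi_k\asymp\chi_0$.

The quantity $H_k=(q_k-a_k)(b_k-q_k)/(b_k-a_k)$ lies in $[d_k/2,d_k]$, and
$$\chi_k=\frac{u_k}{H_k}\cdot\frac{q_k-a_k}{u_k+q_k-a_k}\ \ge\ \frac{u_k}{u_k+q_k-a_k}.$$
Thus $\chi_k\le2u_k/d_k$. If $\chi_k\le1/2$, then $u_k\le q_k-a_k$, and so $\chi_k\ge u_k/(2d_k)$.

Choose $\sigma$ so small that $u_0\le\sigma d_0$ implies $\chi_k\le1/2$ for all $k$. For such $y$ we get $u_k/d_k\asymp u_0/d_0$. The same argument applies to the left of $q$. Hence
$$\frac{w_ky-w_kq}{y-q}\asymp\frac{d_k}{d_0}\qquad\text{for all } y\in M\setminus\{q\}.$$
In particular, $w_k'(q)\asymp d_k/d_0$ and $|w_kM|\lesssim d_k$. By \eqref{Dsum} and Claim (1),
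$$|D_{w_k}(q,y)|\lesssim\sum_jd_j^{1+\alpha}\lesssim1\qquad\text{for } y\in M.$$
The definition of $D_{w_k}(q,y)$ now gives \eqref{wk}.

\medskip
\noindent{\bf Finishing the proof.}
By \eqref{wk}, the arc $wM$ extends to distance $\asymp d_n$ on each side of $p$. Let $l\ge0$ be the least integer with $h^lU\subset wM$. Then
$$|h^lU|\asymp d_n.$$
The upper bound is clear, and so is the lower bound when $l=0$. When $l\ge1$, the arc $h^{l-1}U$ contains $p$ and is not contained in $wM$, so its length is $\gtrsim d_n$.

Consider the word $(h,\dots,h,s_n^{-1},\dots,s_1^{-1})$, in which $h$ occurs $l$ times at the start. Its product is $g=w^{-1}h^l$. Its prefixes are the elements $h^i$ for $0\le i\le l$ and the elements $w_kg$ for $0\le k<n$.

The lengths $|h^iU|$ decrease geometrically. So the maps $h^i$ have uniformly bounded distortion on $U$, and boundedly many of these lengths lie in any range $(t/2,t]$.

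By \eqref{wk}, on $U$ we have
$$(w_kg)'\asymp\frac{d_k}{d_0}\cdot\frac{d_0}{d_n}\cdot|h^lU|\asymp d_k .$$
The arc $w_kgU$ therefore has length $\asymp d_k$, and it contains $q_k$. By \eqref{sep}, the distance from $q_j$ to $q_k$ is at least $d_j$ for $j<k$. Hence, among the indices with $t/2<|w_kgU|\le t$, the points $q_k$ are at mutual distances $\gtrsim t$. Only boundedly many of them can lie within distance $t$ of a given point. This verifies Definition \ref{defc}.

Finally, $q\in gU\subset M\subset T$, and $|gU|\asymp d_0$, which is the distance from $q$ to an endpoint of $T$.
\end{proof}

We fix the constant $C$ of Proposition \ref{expand}. An element of $\Ga$ is called \emph{controlled} if it is the product of a $C$-controlled word.

\begin{lemma}\label{cpt}
If $g_n\in\Ga$ are controlled, then a subsequence of $g_n'/|g_nU|$ converges in $C^1(U)$ to a positive function.
\end{lemma}
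\begin{proof}
Let $\ga_k$ be the prefixes of a $C$-controlled word with product $g$. Definition \ref{defc}(2) gives $\sum_k|\ga_kU|^{1+\alpha}\le C\sum_{i\ge 0}2^{-i\alpha}$. By Definition \ref{defc}(1) and \eqref{Dsum}, we get $|D_g(x,y)|\lesssim|x-y|^{1+\alpha}$ on $U\times U$. Now apply Lemma \ref{koebe}(2).
\end{proof}

\subsection*{Magnifying sets of positive measure}
\begin{lemma}\label{zoom}
Let $K_n\subset\S$ be Borel sets of positive measure. There are controlled elements $g_n$ such that
$$|g_nU|\to0\quad\text{and}\quad|U\setminus g_n^{-1}K_n|\to0 .$$
\end{lemma}
\begin{proof}
Let $|K|>0$ and $\e>0$. By the Lebesgue density theorem and Egorov's theorem, there are $\delta>0$ and a set $K'\subset K$ of positive measure such that
$$|[x-t,x+t]\setminus K|\le\e t\qquad\text{for all }x\in K'\text{ and }t\le\delta.$$
Choose an arc $T$ with both endpoints in $K'$ and $0<|T|\le\min(\e,\delta/C,1/2)$. Let $g$ be given by Proposition \ref{expand}. Then $|gU|\le\e$ and $|gU\setminus K|\le\e C|gU|$. By Definition \ref{defc}(1), $|U\setminus g^{-1}K|\le C^2\e$. Apply this with $K=K_n$ and $\e=1/n$.
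\end{proof}

\begin{cor}\label{erg}
The action $\rho_1$ is ergodic with respect to $\Leb$.
\end{cor}
\begin{proof}
By Lemma \ref{zoom}, an invariant set of positive measure has full measure in $U$. By minimality, finitely many translates of $U$ cover $\S$.
\end{proof}

\subsection*{Measurable affine structures}
For a function $\theta$ and $\ga\in\Ga$, set
$$\ga^*\theta=(\theta\circ\ga)\,\ga'+\ga''/\ga' .$$
This is the transformation rule for affine connections, and $(\ga_1\ga_2)^*=\ga_2^*\ga_1^*$.

\begin{prop}\label{aff}
Let $E\subset \S$ be a Borel set of positive measure, and let $\theta:E\to\R$ be a bounded Borel function. Then, for some $\ga\in\Ga$, we have $\ga^*\theta\ne\theta$ on a subset of $E\cap\ga^{-1}E$ of positive measure.
\end{prop}
\begin{proof}
Suppose not. Then the functions $\ga^*\theta$, defined on the sets $\ga^{-1}E$, agree almost everywhere on overlaps. By Corollary \ref{erg}, they define a measurable function $\Theta$ on $\S$ which extends $\theta$ and satisfies $\ga^*\Theta=\Theta$ almost everywhere, for all $\ga\in\Ga$.

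Apply Lemma \ref{zoom} with $K_n=E$. Almost everywhere on $U\cap g_n^{-1}E$, we have
$$|\Theta-g_n''/g_n'|\le C|g_nU|\sup|\theta|,$$
and the right side tends to $0$. By Lemma \ref{cpt}, a subsequence of $g_n''/g_n'$ converges uniformly on $U$. So $\Theta$ agrees almost everywhere on $U$ with a continuous function. By invariance and minimality, we may assume that $\Theta$ is continuous on $\S$. Then $h^*\Theta=\Theta$ everywhere.

Let $\Psi$ be a primitive of $\Theta$ on $\R$, and lift $h$ so that it fixes $p$. The function $\log h'+\Psi\circ h-\Psi$ has zero derivative, so it is constant. Hence $h'=h'(p)<1$ at every fixed point of this lift. But if $p_1\le p+1$ is the first fixed point to the right of $p$, then $hx<x$ on $(p,p_1)$, which forces $h'(p_1)\ge1$. This is a contradiction.
\end{proof}

\section{Graph measures and distortion of the second action}\label{gra}
In this section and the next, $f$ is an equivariant, essentially finite-to-one Borel map which is not singular.

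\subsection*{The Jacobian}
Choose an invariant conull Borel set $X$ on which $f$ has finite fibers and is equivariant everywhere. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Ke}, $X$ is a countable union of Borel sets on which $f$ is injective. In particular, Borel subsets of $X$ have Borel images, and the fiber counts below are Borel functions.

The function $x\mapsto\#(X\cap f^{-1}(f(x)))$ is invariant. By Corollary \ref{erg}, after shrinking $X$ we may assume that it equals a constant $N_0$. Define a measure of total mass at most $N_0$ by
$$\mu(E)=\int_{\S}\#(E\cap X\cap f^{-1}(v))\,dv .$$
If we identify $X$ with the graph of $f|_X$, then $\Leb$ and $\mu$ are the two graph measures mentioned in the introduction.

\begin{lemma}\label{jac}
After shrinking $X$ to a smaller invariant conull Borel set, there is an integrable Borel function $J:X\to(0,\infty)$ with the following properties.
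\begin{enumerate}
\item Equation \eqref{coh} holds for all $x\in X$ and $\ga\in\Ga$.
\item For every Borel set $E\subset X$, we have $N_0^{-1}\int_EJ\le|f(E)|\le\int_EJ$. If $f$ is injective on $E$, then $|f(E)|=\int_EJ$.
\end{enumerate}
\end{lemma}
\begin{proof}
By equivariance and a change of variables in the second circle,
$$\mu(\ga E)=\int_E\rho_2(\ga)'\circ f\,d\mu .$$
The absolutely continuous and singular parts of $\mu$ obey the same rule. So the density $J$ of the absolutely continuous part satisfies \eqref{coh} almost everywhere.

If $J=0$ almost everywhere, then some conull subset $Z\subset X$ has $\mu(Z)=0$. Then $|f(Z)|=0$, and $f$ is singular, contrary to our assumption. Hence $J>0$ almost everywhere, by \eqref{coh} and ergodicity.

Now remove from $X$ an invariant null set which carries the singular part of $\mu$ and contains the points where $0<J<\infty$ or \eqref{coh} fails. Then $\mu(E)=\int_EJ$ for $E\subset X$, and (2) follows from the definition of $\mu$.
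\end{proof}

We extend $J$ by zero outside $X$.

\subsection*{A weak type inequality}
The arcs $g_kU$ of a controlled word have bounded overlap at each scale, but the number of scales is not bounded. The next estimate holds because each value of $J$ contributes significantly to only a few scales.

\begin{prop}\label{weak}
For every $C$-controlled word with prefixes $g_k$, and every $t>0$,
$$\Big|\Big\{y\in U:\ \sum_k\big(g_k'(y)J(g_ky)\big)^{1+\alpha}\ge t^{1+\alpha}\Big\}\Big|\lesssim\frac{\|J\|_{L^1}}t .$$
\end{prop}
\begin{proof}
We use only that $J$ is nonnegative and integrable. Replacing $J$ by $J/t$, we may thus assume $t=1$. Let $\eta(u)=\min(u,1)^{1+\alpha}$. On the set in question, $\sum_k\eta\big(g_k'(y)J(g_ky)\big)\ge1$. So it suffices to bound the integral of this sum over $U$.

Let $\ell=2^{-i}$ with $i\ge0$, and suppose that $\ell/2<|g_kU|\le\ell$. Then $g_k'\asymp\ell$ on $U$. Changing variables,
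$$\int_U\eta\big(g_k'(y)J(g_ky)\big)\,dy\lesssim\frac1\ell\int_{g_kU}\eta(\ell J(z))\,dz .$$
We sum over $k$ and use Definition \ref{defc}(2):
$$\int_U\sum_k\eta\big(g_k'(y)J(g_ky)\big)\,dy\lesssim\int_{\S}\sum_{\ell}\frac{\eta(\ell J(z))}{\ell}\,dz .$$
For each $u>0$, summing over dyadic $\ell$ gives
$$\sum_\ell\frac{\eta(\ell u)}\ell=\sum_{\ell\le1/u}\ell^\alpha u^{1+\alpha}+\sum_{\ell>1/u}\frac1\ell\lesssim u .$$
Hence the integral is $\lesssim\|J\|_{L^1}$.
\end{proof}

\subsection*{Magnifying both actions at once}
\begin{prop}\label{joint}
Let $g_n\in\Ga$ be controlled elements such that $J\circ g_n$ converges in measure on $U$ to a constant $c\in(0,\infty)$. Set $\la_n=|g_nU|$. After passing to a subsequence, there are a compact arc $W$ and positive functions $\psi_1\in C^1(U)$ and $\psi_2\in C^1(W)$ such that:
\begin{enumerate}
\item the set $E=X\cap U\cap f^{-1}(W)$ has positive measure;
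\item $\rho_1(g_n)'/\la_n\to\psi_1$ in $C^1(U)$, and $\rho_2(g_n)'/\la_n\to\psi_2$ in $C^1(W)$;
\item $J(y)=c\,\psi_1(y)/\psi_2(f(y))$ for almost every $y\in E$.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma \ref{cpt} provides $\psi_1$. For each $n$, fix a $C$-controlled word with product $g_n$, and denote its prefixes by $g_{n,k}$.

By Proposition \ref{weak} and the hypothesis on $J\circ g_n$, we can choose $L,t\ge1$ so that the following holds for all large $n$. There is a Borel set $Y_n\subset X\cap U$ with $|Y_n|\ge|U|/2$ on which
$$L^{-1}\le J\le L,\qquad \frac c2\le J\circ g_n\le2c,\qquad \sum_k\big(g_{n,k}'\cdot J\circ g_{n,k}\big)^{1+\alpha}\le t^{1+\alpha}.$$
Set $R=2(Lt)^{1+\alpha}$. By \eqref{coh}, every $v\in f(Y_n)$ satisfies
\begin{equation}\label{good}
\sum_k\rho_2(g_{n,k})'(v)^{1+\alpha}\le \frac R2\qquad\text{and}\qquad\frac{c}{2CL}\le\frac{\rho_2(g_n)'(v)}{\la_n}\le2cCL .
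\end{equation}
By Lemma \ref{jac}(2), $|f(Y_n)|\ge|U|/(2LN_0)$.

Cover $\S$ by finitely many compact arcs $I$ with $e^4C_0R|I|^{1+\alpha}\le1$. After passing to a subsequence, there are one such arc $I$ and a number $\delta>0$ with $|f(Y_n)\cap I|\ge2\delta$ for all $n$. Choose $v_n<w_n$ in $f(Y_n)\cap I$ such that
$$|f(Y_n)\cap[v_n,w_n]|\ge\delta.$$
We may assume that $v_n\to v$ and $w_n\to w$. Then $|f(X\cap U)\cap[v,w]|\ge\delta$. So there is a compact arc $W\subset(v,w)$ which meets $f(X\cap U)$ in a set of positive measure. By Lemma \ref{jac}(2), this gives (1).

By \eqref{good}, Lemma \ref{two} applies to the word of $g_n$, acting through $\rho_2$, on the arc $[v_n,w_n]$. This arc contains $W$ for all large $n$. Hence the maps $\rho_2(g_n)$ satisfy the hypotheses of Lemma \ref{koebe}(2) on $W$, with $A$ independent of $n$. This gives (2).

Finally, write \eqref{coh} for $\ga=g_n$, divide by $\la_n$, and take the limit in measure on $E$. This gives (3).
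\end{proof}

\section{Smoothness of equivariant maps}\label{pro}
We apply Proposition \ref{joint} twice. The first application makes $f$ smooth on a set of positive measure, and the second makes it smooth on an arc.

\begin{lemma}\label{piece}
There are an open arc $I$, a $C^1$ embedding $\kappa:I\to\S$ with nowhere vanishing derivative, and a Borel set $K\subset I\cap X$ of positive measure such that $f=\kappa$ on $K$.
\end{lemma}
\begin{proof}
Choose $c\in(0,\infty)$ such that all the sets $K_n=\{|J-c|<1/n\}$ have positive measure. The elements $g_n$ given by Lemma \ref{zoom} satisfy the hypothesis of Proposition \ref{joint}. Let $W,E,\psi_1,\psi_2$ be as in that proposition. After removing a null set from $E$, we may assume that $E\subset\inte U$, that $f(E)\subset\inte W$, and that Proposition \ref{joint}(3) holds at every point of $E$.

For $\ga\in\Ga$, consider the $C^1$ functions
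\begin{align*}
F_\ga&=\log\frac{(\psi_1\circ\rho_1(\ga))\,\rho_1(\ga)'}{\psi_1}&&\text{on }\inte U\cap\rho_1(\ga)^{-1}(\inte U),\\
G_\ga&=\log\frac{(\psi_2\circ\rho_2(\ga))\,\rho_2(\ga)'}{\psi_2}&&\text{on }\inte W\cap\rho_2(\ga)^{-1}(\inte W).
\end{align*}
Substituting $J=c\,\psi_1/(\psi_2\circ f)$ into \eqref{coh}, we obtain
\begin{equation}\label{FG}
F_\ga=G_\ga\circ f\qquad\text{on }E\cap\ga^{-1}E .
\end{equation}

Let $\theta=\psi_1'/\psi_1$, which is bounded on $U$. Then $F_\ga'=\ga^*\theta-\theta$. By Proposition \ref{aff}, there is $\ga\in\Ga$ such that $F_\ga'\ne0$ on a subset of $E\cap\ga^{-1}E$ of positive measure. Hence there is an open arc $I_1$ on which $F_\ga'$ does not vanish and such that $E_1=I_1\cap E\cap\ga^{-1}E$ has positive measure.

The critical values of the $C^1$ function $G_\ga$ form a null set. So does their preimage under $F_\ga|_{I_1}$. By \eqref{FG}, it follows that $G_\ga'(f(y))\neq0$ for almost every $y\in E_1$. Thus there is an open arc $I_2$ on which $G_\ga'$ does not vanish and such that $K=E_1\cap f^{-1}(I_2)$ has positive measure. Now take
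$$I=I_1\cap F_\ga^{-1}(G_\ga(I_2))\qquad\text{and}\qquad\kappa=(G_\ga|_{I_2})^{-1}\circ F_\ga|_I.$$
By \eqref{FG}, we have $K\subset I$ and $f=\kappa$ on $K$.
\end{proof}

\begin{lemma}\label{arc}
On some nonempty open arc, $f$ agrees almost everywhere with a $C^1$ map with nowhere vanishing derivative.
\end{lemma}
\begin{proof}
Let $I,\kappa,K$ be as in Lemma \ref{piece}. By Lemma \ref{jac}(2), $J=|\kappa'|$ almost everywhere on $K$. Choose $x_0\in I$ such that all the sets $K_n=K\cap(x_0-1/n,x_0+1/n)$ have positive measure. Let $g_n$ be given by Lemma \ref{zoom}.

For large $n$, the arc $g_nU$ meets $K_n$, and its length tends to $0$. So these arcs shrink to $x_0$, and $J\circ g_n\to|\kappa'(x_0)|$ in measure on $U$. Pass to a subsequence, and let $\la_n,W,E,\psi_1,\psi_2$ be given by Proposition \ref{joint}.

For large $n$, the map
$$f_n=\rho_2(g_n)^{-1}\circ\kappa\circ\rho_1(g_n):U\to\S$$
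is a $C^1$ embedding. By equivariance, it coincides with $f$ on $X\cap U\cap g_n^{-1}K_n$, a set whose measure tends to $|U|$. In particular, $|f_n^{-1}(W)|\ge|E|/2$ for large $n$.

Since $f_n(U)$ and $W$ are arcs, $f_n^{-1}(W)$ has at most two components. So it contains an arc of length at least $|E|/4$. After passing to a subsequence, there is a fixed nonempty open arc $V\subset U$ with $f_n(V)\subset W$ for all $n$. On $V$ we have
$$f_n'=(\kappa'\circ g_n)\cdot\frac{\rho_1(g_n)'/\la_n}{(\rho_2(g_n)'/\la_n)\circ f_n}.$$
These derivatives are uniformly bounded. So a subsequence of $f_n$ converges uniformly on $V$ to a map $F:V\to W$. The formula then shows that $f_n'$ converges uniformly to $\kappa'(x_0)\psi_1/(\psi_2\circ F)$. Hence $F$ is $C^1$ with nowhere vanishing derivative. Since $f_n\to f$ in measure, $F=f$ almost everywhere on $V$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
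The two cases are clearly exclusive. Suppose that $f$ is not singular, and let $F:V\to\S$ be given by Lemma \ref{arc}. By minimality, the arcs $\ga V$ cover $\S$. Almost everywhere on $\ga V$, the map $f$ agrees with $\rho_2(\ga)\circ F\circ\rho_1(\ga)^{-1}$. These continuous maps therefore agree on overlaps. They define a $C^1$ map $F:\S\to\S$ with nowhere vanishing derivative, which is thus a covering map. It equals $f$ almost everywhere, and by continuity it is equivariant everywhere.

We pass from $C^1$ to $C^r$ by the argument of Ghys and Tsuboi \cite{GT}. The point $F(p)$ is fixed by $\rho_2(h)$, with multiplier $\la=h'(p)<1$. By Theorem \ref{stern}, there are $C^r$ charts centered at $p$ and $F(p)$ in which both $\rho_1(h)$ and $\rho_2(h)$ become $x\mapsto\la x$. In these charts,
$$F(x)=\la^{-n}F(\la^nx)\longrightarrow F'(0)\,x\qquad\text{as }n\to\infty.$$
So $F$ is of class $C^r$ near $p$. By equivariance and minimality, it is of class $C^r$ everywhere.

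Finally, if $f$ is essentially injective, then the covering $F$ has degree $\pm1$, and so it is a diffeomorphism. \qed

\subsection*{Proof of Corollary \ref{top}}
If the conjugacy is singular, it maps a conull set to a null set. Being monotone, it then has zero derivative almost everywhere. Otherwise, by Theorem \ref{main} and continuity, it is a $C^r$ diffeomorphism. \qed

\subsection*{Proof of Corollary \ref{cent}}
Apply Theorem \ref{main} with $\rho_2=\rho_1$. It shows that the centralizer $Z$ consists of $C^r$ diffeomorphisms. The fixed set of an element of $Z$ is closed and $\Ga$-invariant, so $Z$ acts freely on $\S$ by minimality.

The fixed points of $h$ with multiplier $h'(p)$ form a nonempty, closed and discrete set, which is therefore finite. The group $Z$ permutes this set freely, so $Z$ is finite. A finite group acting freely on the circle is cyclic. \qed

\end{document}
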